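\documentclass[10pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{problemA}{Problem A}
\newtheorem*{problemB}{Problem B}
\newtheorem*{problemC}{Problem C}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}
\def\Mbar{\overline{\mathcal{M}}}

\title{Stable curves over the projective line over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

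\begin{document}

\begin{abstract}
By theorems of Fontaine and Abrashkin, there is no smooth proper curve of positive genus over $\Z$. We show that stable curves, in contrast, move in complete rational families over $\Z$: for every $g\geq2$ there is a stable curve of genus $g$ over $\P^1_\Z$ that is generically smooth and non-isotrivial in every characteristic. In genus one, we obtain a finite flat cover of the stack $\Mbar_{1,1}$ by $\P^1_\Z$, with an explicit equation. Both results follow from a local-global principle. An open subscheme of $\P^N_\Z$ receives a non-constant morphism from $\P^r_\Z$ if and only if it has a point over every $\F_p$ and its complement has codimension greater than $r$ in every fibre.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
In 1962, Shafarevich (\cite{Shafarevich}) asked whether a curve of positive genus over $\Q$ can have good reduction at every prime. Fontaine (\cite{Fontaine}) and Abrashkin (\cite{Abrashkin}) proved that it cannot. As a consequence, $\P^1_\Z$ is the only connected smooth proper curve over $\Z$. For the analogous question about surfaces, see Schr\"oer (\cite{Schroeer}) and Bernasconi, Martin and Patakfalvi (\cite{BMP}).

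The moduli stack $\Mbar_g$ of stable curves is smooth and proper over $\Z$, and it does have integral points. The next thing to ask is whether it contains a smooth proper curve over $\Z$, that is, a projective line. Over an algebraically closed field, a Lefschetz pencil provides one. A Lefschetz pencil over $\Q$, however, only gives a stable curve over $\P^1_{\Z[1/n]}$ for some $n$, since its members may acquire cusps modulo finitely many primes. We ask for a family without any exceptional prime.

\begin{problemA}
Let $g\geq2$. Is there a non-isotrivial stable curve of genus $g$ over $\P^1_\Z$ whose generic fibre is smooth?
\end{problemA}

In genus one, this becomes a question about covers of stacks. Kresch and Vistoli (\cite{KV}) proved that, over a field, a smooth separated Deligne--Mumford quotient stack with quasi-projective coarse space has a finite flat cover by a smooth scheme. For $\Mbar_{1,1}$, such covers are given by level structures. The moduli problems of level $n$ extend to $\Z$ (\cite{KM}), but in general they are smooth only over $\Z[1/n]$.

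\begin{problemB}
Does the stack $\Mbar_{1,1}$ over $\Z$ have a finite flat cover by a scheme that is smooth over $\Z$?
\end{problemB}

Every component of such a cover must be $\P^1_\Z$. The first attempts fail. Pencils of plane cubics give rational elliptic surfaces, and we will see that the elliptic surface of a cover can be neither rational nor a K3 surface.

In a sufficiently ample linear system, the curves with a singularity worse than a node form a subset of codimension two. Both problems therefore lead to a third one.

\begin{problemC}
Let $1\leq r\leq N$. Which open subschemes $U\subset\P^N_\Z$ admit a non-constant morphism $\P^r_\Z\to U$?
\end{problemC}

Two conditions are necessary: $U$ has a point over every $\F_p$, and its complement has codimension greater than $r$ in every fibre. Under the second condition, earlier work gives two partial answers. The theorem of Rumely (\cite{Rumely}; see also \cite{MB}) provides a linear $\P^r$ in $U$, but only over the ring of integers of some number field. The hypersurface theorems of Gabber, Liu and Lorenzini (\cite{GLL}) provide projective subschemes of $U$ of relative dimension $r$ over $\Z$, but these need be neither smooth nor rational. The opposite problem of constructing finite morphisms \emph{to} $\P^r_\Z$ is solved in \cite{CMBPT}, \cite{GLL} and \cite{BE}. From this circle of ideas we borrow the use of the finiteness of Picard groups, which goes back to Skolem's problem.

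We show that the two necessary conditions are sufficient (Theorem \ref{thmC}) and deduce that Problems A and B have positive answers (Theorems \ref{thmA} and \ref{thmB}). We know of no earlier answer to these problems, nor of a source that states them in this form.

For $r=1$, the idea is as follows. Fix an integral point $x$ of $U$ and a one-parameter family of lines through $x$. Some of these lines meet the complement of $U$. We construct a rational curve of high degree on the cone swept out by the family, which crosses the bad lines only at the vertex $x$.

Section \ref{forms} collects three facts about integral forms. Section \ref{open} contains the construction and solves Problem C. In section \ref{nodal}, we apply it to spaces of nodal curves and solve Problem A. Section \ref{genus_one} treats genus one: we solve Problem B, write down an example and prove a restriction on the degree.

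\section{Preliminaries on forms}
\label{forms}

\noindent
A \emph{form} is a homogeneous polynomial with integer coefficients. It is \emph{primitive} if it is non-zero modulo every prime. A product of primitive forms is primitive. We say that binary forms \emph{have no common zero} if they have none in $\P^1(k)$ for every algebraically closed field $k$, of any characteristic.

For a closed subset $Z\subset\P^N_\Z$, we write $Z_p$ for its fibre over $\F_p$ and $\hat Z\subset\A^{N+1}_\Z$ for its affine cone, which by convention contains the zero section. We put $\dim\emptyset=-1$.

\begin{lemma}\label{primitive}
Let $W\subset\P^N_\Z$ be closed, with $W_p\neq\P^N_{\F_p}$ for all primes $p$. Then some primitive form of positive degree vanishes on $W$.
\end{lemma}

\begin{proof}
Taking products, we may assume that $W$ is irreducible. If $W$ has points in characteristic zero, then $W_\Q\neq\P^N_\Q$. A non-zero form that vanishes on $W_\Q$ can be scaled to be primitive, and it vanishes on the closure $W$. If $W$ lies in the fibre over $p$, choose a form over $\F_p$ that vanishes on $W$ and has a coefficient equal to $1$. Lift it to $\Z$ keeping that coefficient.
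\end{proof}

\begin{lemma}\label{kronecker}
Let $H\in\Z[X_0,\dotsc,X_N]$ be a primitive form. There is a tuple $e=(e_0,\dotsc,e_N)$ of binary forms of one positive degree such that $H(e)$ is primitive.
\end{lemma}

\begin{proof}
We use Kronecker's substitution. Choose $D>\deg H$ and put $e_i=s^{D^i}t^{D^N-D^i}$. By the uniqueness of expansions in base $D$, different monomials of $H$ give different monomials in $s$ and $t$. Hence $H(e)$ has the same non-zero coefficients as $H$.
\end{proof}

The next lemma is well known, cf.\ \cite{MB}, \cite{CMBPT} and \cite{GLL}.

\begin{lemma}\label{unit}
Let $f\in\Z[s,t]$ be a primitive form of positive degree. There are binary forms $P$ of arbitrarily large degree such that $P$ and $f$ have no common zero.
\end{lemma}

\begin{proof}
The subscheme $T=\{f=0\}$ of $\P^1_\Z$ is finite and flat over $\Z$. Since $T$ is affine, $\Pic T=\Pic T_{\mathrm{red}}$. This is the Picard group of an order in a product of number fields, so it is finite. Thus $\cO_T(M)$ has a nowhere vanishing section for arbitrarily large $M$. For $M\geq\deg f$, the group $H^1(\P^1_\Z,\cO(M-\deg f))$ vanishes, and the section lifts to a form $P$.
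\end{proof}

\section{Projective spaces in open subschemes}
\label{open}

\noindent
Throughout this section, $Z\subset\P^N_\Z$ is a closed subset and $U$ is its complement. We construct morphisms $\P^r_\Z\to U$ by induction on $r$, starting from an integral point.

\begin{df}
Let $\varphi$ be a tuple of $N+1$ forms of one positive degree in $n$ variables. We say that $\varphi$ \emph{avoids $Z$} if $\varphi(u)\notin\hat Z(k)$ for every algebraically closed field $k$ and every non-zero $u\in k^n$.
\end{df}

Since $\hat Z$ contains the zero section, such a tuple defines a morphism $\P^{n-1}_\Z\to U$. This morphism is finite, because $\cO(1)$ pulls back to an ample line bundle.

\begin{lemma}\label{join}
Let $\varphi(u_1,\dotsc,u_n)$ avoid $Z$, and assume that $\dim Z_p\leq N-n-1$ for all $p$. There is a primitive form $H$ of positive degree with the following property. For every algebraically closed field $k$, every $u\in k^n$ and every $y\in k^{N+1}$,
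\[ H(y)\neq0 \quad\Longrightarrow\quad \varphi(u)+y\notin\hat Z(k). \]
\end{lemma}

\begin{proof}
Let $d$ be the degree of $\varphi$, and consider
\[ \pi:\hat Z\times\A^n_\Z\longrightarrow\A^{N+1}_\Z,\qquad (z,u)\longmapsto z-\varphi(u). \]
This morphism is homogeneous if $z$ has weight $d$ and $u$ has weight $1$. As $\varphi$ avoids $Z$, the preimage of the zero section is set-theoretically the zero section. By the graded Nakayama lemma, $\pi$ is finite. Its image is therefore a closed cone, whose fibre over $p$ has dimension at most $(N-n)+n=N$. By Lemma \ref{primitive}, a primitive form $H$ vanishes on this cone. If $\varphi(u)+y\in\hat Z(k)$, then $y$ lies in the image of $\pi$, and so $H(y)=0$.
\end{proof}

\begin{prop}\label{extension}
Let $\varphi(u_1,\dotsc,u_n)$ avoid $Z$, where $n\geq1$, and assume that $\dim Z_p\leq N-n-1$ for all $p$.
\begin{enumerate}
\item\label{ext1} There are $M\geq1$ and a tuple $\psi(s,t,u_2,\dotsc,u_n)$ that avoids $Z$ and satisfies
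\[ \psi(s,0,u_2,\dotsc,u_n)=\varphi(s^M,u_2^M,\dotsc,u_n^M). \]
\item\label{ext2} Let $n=1$ and $\varphi=u_1x$ with $x\in\Z^{N+1}$. Given a primitive form $G$ in $N+1$ variables, we can choose $\psi$ such that $G(\psi)$ is primitive.
\end{enumerate}
\end{prop}

\begin{proof}
Take $H$ as in Lemma \ref{join}. In the situation of \eqref{ext2}, replace $H$ by $GH$. By Lemma \ref{kronecker}, there is a tuple $e(s,t)$ of some degree $a$ such that $h=H(e)$ is primitive. By Lemma \ref{unit}, there is a form $P(s,t)$ of degree $M>a+\deg h$ that has no common zero with $th$. Then $P(1,0)=\pm1$, and we may assume that $P(1,0)=1$. With $d=\deg\varphi$, put
\[ Q=t^{\,dM-a-\deg h}\,h \qquad\text{and}\qquad \psi=\varphi(P,u_2^M,\dotsc,u_n^M)+Q\cdot e. \]
The entries of $\psi$ are forms of degree $dM$. The exponent of $t$ in $Q$ is positive, which gives the formula for $t=0$.

To see that $\psi$ avoids $Z$, evaluate it at a non-zero point $(s,t,u_2,\dotsc,u_n)$ over an algebraically closed field $k$. If $Q(s,t)\neq0$, then $h(s,t)\neq0$. Hence $H(Q\cdot e)=Q^{\deg H}h$ does not vanish at the point, and the value of $\psi$ is not in $\hat Z(k)$ by Lemma \ref{join}.

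If $Q(s,t)=0$, then the value of $\psi$ is $\varphi(P(s,t),u_2^M,\dotsc,u_n^M)$. The argument of $\varphi$ is non-zero: either $(s,t)\neq0$, and then $P(s,t)\neq0$ because $th$ vanishes at $(s,t)$, or some $u_i$ is non-zero. Since $\varphi$ avoids $Z$, this proves \eqref{ext1}.

In the situation of \eqref{ext2}, we have $\psi=P\cdot x+Q\cdot e$ and thus
\[ G(\psi)\equiv Q^{\deg G}\,G(e)\pmod P. \]
Suppose that $G(\psi)$ vanishes modulo a prime $p$. The forms $P$ and $Q$ are coprime in $\F_p[s,t]$, so $P$ divides $G(e)$ in this ring. But $G(e)$ divides $h$, which is non-zero modulo $p$ and has smaller degree than $P$. This is a contradiction.
\end{proof}

The induction starts with the following form of strong approximation. It is a special case of Ekedahl's sieve (\cite{Ekedahl}), and we include a direct proof.

\begin{lemma}\label{point}
If $\dim Z_p\leq N-2$ and $U(\F_p)\neq\emptyset$ for all $p$, then $U(\Z)\neq\emptyset$.
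\end{lemma}

\begin{proof}
By semicontinuity, $\dim Z_\Q\leq N-2$. Choose $x\in\Z^{N+1}$ outside $\hat Z(\Q)$. The cone $\hat Z_\Q+\A^1\cdot x$ has dimension at most $N$, so a non-zero form $H$ vanishes on it. There is a finite set $\Sigma$ of primes such that, for $p\notin\Sigma$, we have $x\notin\hat Z(\F_p)$ and $H$ vanishes on $\hat Z_p+\A^1\cdot x$.

By the Chinese remainder theorem, there is an $e\in\Z^{N+1}$ with $H(e)\neq0$ whose reduction lies outside $\hat Z(\F_p)$ for all $p\in\Sigma$. Let $l$ be the product of the primes in $\Sigma$, let $m$ be the largest divisor of $H(e)$ that is prime to $l$, and put $y=lx+me$.

If $p\mid l$, then $y$ is a non-zero multiple of $e$ modulo $p$. If $p\mid m$, then $y$ is a non-zero multiple of $x$ modulo $p$. For all other primes, $H(y-lx)\not\equiv0\pmod p$. In each case $y\notin\hat Z(\F_p)$, so $y$ defines a point of $U(\Z)$.
\end{proof}

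We can now solve Problem C.

\begin{thm}\label{thmC}
Let $1\leq r\leq N$, and let $U\subset\P^N_\Z$ be open with complement $Z$. The following are equivalent.
\begin{enumerate}
\item\label{C1} There is a non-constant morphism $\psi:\P^r_\Z\to U$.
\item\label{C2} For every prime $p$, we have $U(\F_p)\neq\emptyset$ and $\dim Z_p\leq N-r-1$.
\end{enumerate}
Assume these conditions. Let $x\in U(\Z)$, and let $W\subset\P^N_\Z$ be closed with $W_p\neq\P^N_{\F_p}$ for all $p$. Then $\psi$ can be chosen such that $\psi(1:0:\dotsb:0)=x$ and $\psi(\P^r_{\F_p})\not\subset W$ for all $p$.
\end{thm}

\begin{proof}
Assume \eqref{C1}. Then $U$ has an integral point. Moreover $\psi^*\cO(1)=\cO(d)$ with $d>0$, so $\psi(\P^r_{\F_p})$ is a closed subset of $\P^N_{\F_p}$ of dimension $r$. It is disjoint from $Z_p$, which forces $\dim Z_p\leq N-r-1$.

Assume \eqref{C2}. By Lemma \ref{point}, $U(\Z)$ is not empty. Represent $x\in U(\Z)$ by a primitive vector, so that the tuple $u_1x$ avoids $Z$. By Lemma \ref{primitive}, a primitive form $G$ vanishes on $W$. Proposition \ref{extension} with $n=1$ gives a morphism $\P^1_\Z\to U$ through $x$ that maps no fibre into $W$. Now apply part \eqref{ext1} of the proposition for $n=2,\dotsc,r$. By the formula for $t=0$, each new morphism sends $(1:0:\dotsb:0)$ to $x$, and its image contains the image of the preceding one.
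\end{proof}

\section{Families of nodal curves}
\label{nodal}

\noindent
We apply Theorem \ref{thmC} to spaces of sections of vector bundles. A scheme over an algebraically closed field is a \emph{nodal curve} if each of its closed points is a smooth point of dimension one or a node. We need the usual dimension count for Lefschetz pencils, in a form that holds in every characteristic.

\begin{lemma}\label{jets}
Let $S$ be a smooth variety of dimension $n\geq2$ over an algebraically closed field, and let $E$ be a vector bundle of rank $n-1$ on $S$. Let $V$ be a space of sections of $E$ of dimension $N+1$ that surjects onto $E/\fm_x^3E$ for every closed point $x$.
\begin{enumerate}
\item The points $[v]\in\P^N$ whose zero scheme is not a nodal curve form a set of dimension at most $N-2$.
\item The points $[v]\in\P^N$ whose zero scheme has a node form a set of dimension $N-1$.
\end{enumerate}
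\end{lemma}

\begin{proof}
Fix $x$, local coordinates and a trivialization of $E$, and let $v_0+v_1+v_2$ be the Taylor expansion of $v$ up to order two. The condition $v_0=0$ has codimension $n-1$. Assume it, and view $v_1$ as a linear map from the tangent space to the fibre of $E$. If $v_1$ is surjective, then the zero scheme is a smooth curve at $x$. The condition $\dim\coker v_1=1$ has codimension $2$, and the condition $\dim\coker v_1\geq2$ is empty or has codimension $6$.

Suppose that $\dim\coker v_1=1$. After a linear change, $n-2$ components of $v$ cut out a smooth surface with tangent space $\ker v_1$, and the last component has no linear term. Its quadratic term on the surface is the binary quadratic form $\ker v_1\to\coker v_1$ induced by $v_2$. The point $x$ is a node if and only if the discriminant $b^2-4ac$ of this form is non-zero. The discriminant is a non-zero polynomial in every characteristic.

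Thus the expansions that define a node have codimension $n+1$, and those that define something worse have codimension at least $n+2$. Letting $x$ vary gives (1). The pairs $(x,[v])$ such that $x$ is a node form a variety of dimension $N-1$. Nodes are isolated singularities, so its projection to $\P^N$ has finite fibres. This gives (2).
\end{proof}

\begin{ex}\label{systems}
We will use the following smooth projective $\Z$-schemes $S$ and vector bundles $E$. In each case, we exhibit a nodal zero scheme over every $\F_p$.
\begin{enumerate}
\item[(a)] $S=\P^1\times\P^1$ and $E=\cO(a,b)$, where $a\geq2$ and $b\geq3$. The genus is $(a-1)(b-1)$. Take $f_1(x)f_2(y)=0$, where $f_1$ and $f_2$ are irreducible over $\F_p$ of degrees $a$ and $b$. Geometrically, this is a union of distinct lines of the two rulings.
\item[(b)] $S=\P^2$ and $E=\cO(d)$, where $d\geq4$. The genus is $(d-1)(d-2)/2$. Take the union of the lines $x+\theta y+\theta^2z=0$, where $\theta$ runs through the roots of an irreducible polynomial of degree $d$ over $\F_p$. By Vandermonde's determinant, no three of them meet.
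\item[(c)] $S=\P^4$ and $E=\cO(2)^{\oplus3}$. The genus is $5$. Write $\P^4$ as the hyperplane $x_0+\dotsb+x_5=0$ and take $x_0x_1=x_2x_3=x_4x_5=0$. This curve is nodal because any five of the $x_i$ are linearly independent.
\item[(d)] $S=\overline M_{0,5}$, the quintic del Pezzo surface over $\Z$, and $E=\omega_S^{-2}$. The genus is $6$. Take the boundary divisor, which is the union of the ten lines.
\end{enumerate}
In all cases, $V=H^0(S,E)$ is free and commutes with base change, since $H^1(E)$ vanishes on the fibres. On each fibre, $E$ is a sum of line bundles $A^{2}\otimes B$ with $A$ very ample and $B$ globally generated, so Lemma \ref{jets} applies. A nodal zero scheme is a complete intersection of ample divisors and hence connected. Its dualizing sheaf is the restriction of $\omega_S\otimes\det E$, which is nef.
\end{ex}

We use two standard facts. The stack $\Mbar_g$ is proper over $\Z$ and has a projective coarse space (\cite{DM}, \cite{Knudsen}). A flat proper family of connected nodal curves of genus $g$, with $m$ disjoint sections in the smooth locus and $2g-2+m>0$, has a stabilization, which commutes with base change (\cite{Knudsen}, \cite{BM}). The following theorem solves Problem A.

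\begin{thm}\label{thmA}
For every $g\geq2$, there is a stable curve $\cC\to\P^1_\Z$ of genus $g$ whose restrictions to $\P^1_\Q$ and to every $\P^1_{\F_p}$ are generically smooth and non-isotrivial. Moreover, the following holds.
\begin{enumerate}
\item\label{A1} Let $C$ be a curve over $\Z$ that is cut out by a section of one of the bundles in Example \ref{systems} and all of whose geometric fibres are nodal curves. Then the stabilization of $C$ is the fibre of such a family over $(1:0)$.
\item\label{A2} If $g\leq6$, the generic fibre of $\cC$ can be chosen outside any given proper closed subset of $M_{g,\Q}$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a pair $(S,E)$ from Example \ref{systems}. Every genus $g\geq2$ occurs in case (a) with $(a,b)=(2,g+1)$. Let $\P^N_\Z$ be the space of lines in $V$, and let $U\subset\P^N_\Z$ be the set over which the universal zero scheme has nodal curves as geometric fibres. The universal zero scheme is proper over $\P^N_\Z$, and it is flat wherever its fibres have dimension one. Being a smooth point or a node is an open condition in flat families of curves. Hence $U$ is open, and stabilization gives a morphism $U\to\Mbar_g$.

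By Lemma \ref{jets} and Example \ref{systems}, $U$ satisfies condition \eqref{C2} of Theorem \ref{thmC} with $r=1$. Let $W\subset\P^N_\Z$ be the closed set of sections whose zero scheme is not a smooth curve. By Lemma \ref{jets}, all fibres of $W$, including $W_\Q$, have dimension $N-1$. Theorem \ref{thmC} gives a non-constant morphism $\psi:\P^1_\Z\to U$, through any prescribed point of $U(\Z)$, that maps no fibre into $W$. Let $\cC\to\P^1_\Z$ be the corresponding stable curve. It is generically smooth in every characteristic.

Since $\dim W_\Q=N-1$, the curve $\psi(\P^1_\Q)$ meets $W$. At a point of intersection, the zero scheme is a singular nodal curve with nef dualizing sheaf. Its stabilization only contracts chains of rational curves to nodes, so it is singular as well. Therefore the map from $\P^1_\Q$ to the coarse space of $\Mbar_g$ is not constant. An ample line bundle on the coarse space then pulls back to a line bundle of positive degree on $\P^1_\Z$, so the map is non-constant on every $\P^1_{\F_p}$. This proves the first assertion and \eqref{A1}.

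It is classical that the general curve of genus $2$, $3$, $4$, $5$ and $6$ in characteristic zero is, respectively, a curve of bidegree $(2,3)$, a plane quartic, a curve of bidegree $(3,3)$, an intersection of three quadrics, and a quadric section of the quintic del Pezzo surface; cf.\ \cite{ACGH}. For these choices of $(S,E)$, the map $U_\Q\to\Mbar_{g,\Q}$ is dominant. To obtain \eqref{A2}, add to $W$ the closure of the preimage of the given subset before applying Theorem \ref{thmC}. This closure is flat over $\Z$ and of relative dimension less than $N$, so it contains no fibre.
\end{proof}

\begin{cor}
For every $g\geq2$, there is a semi-abelian scheme of relative dimension $g$ over $\P^1_\Z$ whose generic fibre is a non-isotrivial abelian variety.
\end{cor}

\begin{proof}
Take $\Pic^0_{\cC/\P^1_\Z}$, which is semi-abelian because $\cC$ is stable. If its generic fibre were isotrivial, then so would be the generic fibre of $\cC$, by the rigidity of polarizations and Torelli's theorem.
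\end{proof}

\begin{rem}
We do not claim that the total space $\cC$ is smooth over $\Z$. In particular, Theorem \ref{thmA} does not answer the question of \cite{BMP} whether there is a smooth projective surface of non-negative Kodaira dimension over $\Z$.
\end{rem}

\section{Curves of genus one}
\label{genus_one}

\noindent
We turn to Problem B. Let $\lambda$ be the Hodge bundle on $\Mbar_{1,1}$, so that $\lambda^{12}=j^*\cO(1)$. Recall that a Weierstrass cubic is smooth or nodal if and only if $c_4$ and $\Delta$ do not both vanish.

\begin{thm}\label{thmB}
There is a finite, flat and surjective morphism $\P^1_\Z\to\Mbar_{1,1}$. It can be chosen such that the fibre of the universal curve over $(1:0)$ is the stable model of any given semistable elliptic curve over $\Q$.
\end{thm}

\begin{proof}
Let $\P^8_\Z$ be the space of plane cubics through $o=(0:1:0)$, and let $U$ be the open set of nodal curves that are smooth at $o$. Stabilization of the pointed curves gives a morphism $U\to\Mbar_{1,1}$.

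Work over an algebraically closed field, and let $x\neq o$. Multiplying all conics by a line through $o$ that misses $x$ shows that the cubics through $o$ surject onto $\cO(3)/\fm_x^3\cO(3)$. So Lemma \ref{jets} applies to $S=\P^2-\{o\}$. The cubics that are singular at $o$ form a linear subspace of codimension two. Hence the complement of $U$ has codimension at least two in every fibre. The cubic $y^2z+xyz=x^3$ is a point of $U(\Z)$, and so is the minimal Weierstrass equation of a semistable elliptic curve.

As in the proof of Theorem \ref{thmA}, we obtain a morphism $f:\P^1_\Z\to\Mbar_{1,1}$, through any of these points, whose family has both smooth and singular fibres in characteristic zero. Then $j\circ f$ is not constant, so $f^*\lambda$ is ample. Thus $f$ is quasi-finite. It is also representable and proper, and hence finite. Source and target are smooth of relative dimension one over $\Z$, so $f$ is flat. Its image is open and closed, and $\Mbar_{1,1}$ is connected.
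\end{proof}

The construction can be carried out by hand in Weierstrass form.

\begin{ex}\label{explicit}
Since $27^{64}\equiv1\pmod{256}$, there are integers $\alpha$ and $\beta$ with
\[ 27^{64}-27^{63}\cdot256\,\alpha-256^{64}\beta=1. \]
Put
\[ h=256s^3-27t^3,\qquad Q=t^{188}h,\qquad P=s^{192}-\alpha s^{189}t^3-\beta t^{192}. \]
At a zero of $h$, we have $(s^3,t^3)=\mu\cdot(27,256)$ with $\mu\neq0$, and then $P=\mu^{64}$. At the zero of $t$, we have $P=s^{192}$. So $P$ and $Q$ have no common zero. We claim that all geometric fibres of
\[ y^2+P\,xy+t^3Q^3\,y\ =\ x^3+stQ^2\,x^2 \]
over $\P^1_\Z$ are smooth or nodal. The equation then defines a finite flat cover $f$ with $f^*\lambda=\cO(192)$.

Write $a_1=P$, $a_2=stQ^2$ and $a_3=t^3Q^3$. Where $Q=0$, we have $c_4=P^4\neq0$. Where $Q\neq0$, both $a_3$ and $256a_2^3-27a_3^2=t^3Q^6h$ are non-zero. In characteristic $2$, the equation $c_4=0$ gives $a_1=0$ and then $\Delta=a_3^4\neq0$. In any other characteristic, a cusp would give
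\[ 4x^3+(a_1^2+4a_2)x^2+2a_1a_3x+a_3^2=4(x+w)^3 \]
for some $w\neq0$. Comparing coefficients yields $a_3^2=4w^3$, $a_1^2=9w$ and $4a_2=3w$. Hence $256a_2^3=27a_3^2$, which we have excluded.
\end{ex}

The covers of smallest degree that one might hope for are ruled out by a congruence.

\begin{prop}\label{degree}
Let $f:\P^1_\Z\to\Mbar_{1,1}$ be a morphism with $f^*\lambda=\cO(k)$ and $k>0$. Then $k$ is divisible by $3$. In particular, the associated elliptic surface over $\overline\Q$ is neither rational nor a K3 surface.
\end{prop}

\begin{proof}
Since $H^1(\P^1_\Z,\cO(i))=0$ for $i\geq0$, the family has a global Weierstrass equation whose coefficients $a_i$ are forms of degree $ik$. We use the standard forms $b_i$, $c_i$ and $\Delta$ (\cite{Deligne}). With $K=b_2b_4-18b_6$, they satisfy
\[ c_4=b_2^2-24b_4,\qquad c_6+b_2c_4=12K,\qquad c_4^3-c_6^2=1728\Delta. \]
As $c_4$ and $\Delta$ have no common zero, $\Res(c_4,\Delta)=\pm1$. The third identity gives $\Res(c_4,c_6)=\pm12^{6k}$, and the second then gives $\Res(c_4,K)=\pm12^{2k}$.

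In characteristic $3$, a common zero of $b_2$ and $b_4$ is a common zero of $c_4$ and $\Delta$. So $\rho=\Res(b_2,b_4)$ is prime to $3$. The first identity gives $\Res(c_4,b_2b_4)=\pm24^{2k}\rho^3$. Dividing, we obtain
\[ \pm\frac1{4^k\rho^3}\ =\ \prod_{\xi}\Bigl(1-\frac{18\,b_6(\xi)}{b_2(\xi)\,b_4(\xi)}\Bigr), \]
where $\xi$ runs through the zeros of $c_4$ in $\P^1(\overline\Q_3)$, counted with multiplicity.

Represent $\xi$ by integral coordinates, one of which is a unit, and normalize the valuation by $v(3)=1$. From $b_2(\xi)^2=24b_4(\xi)$, we see that $b_2(\xi)$ is not a unit. Hence $b_4(\xi)$ is a unit and $v(b_2(\xi))=1/2$. So each factor of the product differs from $1$ by an element of valuation at least $3/2$. The product is a rational number, and therefore it is congruent to $1$ modulo $9$. Since $\rho^3\equiv\pm1\pmod 9$, we find that $4^k\equiv\pm1\pmod9$, which means that $3\mid k$.

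Rational elliptic surfaces have $k=1$, and elliptic K3 surfaces have $k=2$.
\end{proof}

\begin{rem}
A pencil of plane cubics has $k=1$. By Proposition \ref{degree}, the open set $U\subset\P^8_\Z$ from the proof of Theorem \ref{thmB} therefore contains no line over $\Z$. Thus the morphism in Theorem \ref{thmC} cannot in general be chosen to be linear.
\end{rem}

\end{document}
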